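\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}

\begin{document}

\title[The removal lemma for one equation]{The Removal Lemma for One Equation over Abelian Groups is not Quasipolynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the removal lemma for linear systems over abelian groups admits no quasipolynomial bound, already for one fixed equation in four variables over groups of bounded exponent. There are sets which are $\epsilon$--far from being solution--free and contain only a proportion $\exp(-\exp(c\sqrt{\log(1/\epsilon)}))$ of the solutions. The same bound is obtained for $k$ equations in $m$ variables whenever $m\ge k+2$ and $(k,m)\neq(1,3)$. The case $(k,m)=(1,3)$ is shown to be equivalent to the triangle removal lemma.
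\end{abstract}

\maketitle

\section{Introduction}

The arithmetic removal lemma of Green \cite{Green} says that, if the equation
\begin{equation}\label{eq:green}
x_1+x_2+\cdots+x_m=0
\end{equation}
has few solutions in given subsets of a finite abelian group, then a few deletions from these subsets destroy all of them. It is the counterpart of the triangle removal lemma of Ruzsa and Szemer\'edi \cite{RS}. Shapira \cite{Shapira} and Kr\'al', Serra and Vena \cite{KSV12} extended it to linear systems over finite fields. The following version for abelian groups is due to the last three authors \cite{KSV13}. Here $d_k(A)$ is the greatest common divisor of the $k\times k$ minors of $A$.

\begin{theorem}[\cite{KSV13}]\label{t.ksv}
For all $m\ge k\ge 1$ and $\epsilon>0$ there is $\delta>0$ with the following property. Let $A$ be a $k\times m$ integer matrix, let $G$ be an abelian group of order $n$ coprime with $d_k(A)$, let $b\in G^k$ and let $X_1,\ldots,X_m\subset G$. If $Ax=b$ has at most $\delta n^{m-k}$ solutions in $X_1\times\cdots\times X_m$, then all of them can be destroyed by deleting at most $\epsilon n$ elements from each $X_i$.
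\end{theorem}

Vena \cite{Vena} later removed the condition on $d_k(A)$. Write $\delta_{k,m}(\epsilon)$ for the supremum of the admissible values of $\delta$ in Theorem \ref{t.ksv}. If $m\le k+1$ and $\epsilon<1$, deleting one coordinate of each solution shows that $\delta_{k,m}(\epsilon)\ge\epsilon$. For $m\ge k+2$ the proof goes through hypergraph regularity, and Shapira \cite{Shapira} raised the problem of the true dependence of $\delta$ on $\epsilon$, pointing out that it is open even for one equation.

For equation \eqref{eq:green} in arbitrary groups, $1/\delta$ is at most a tower of height $O_m(\log(1/\epsilon))$, by \cite{Fox,KSV09}. In $\F_p^r$, with $p$ fixed, every single equation has a polynomial bound, by the theorems of Fox and Lov\'asz \cite{FL} and Fox, Lov\'asz and Sauermann \cite{FLS}. In the other direction, the sets of Behrend \cite{Behrend} give $\delta\le\exp(-c\log^2(1/\epsilon))$, and those of Rankin \cite{Rankin} give higher powers of the logarithm for longer progressions. See Hunter \cite{Hunter} for a recent improvement of the constant $c$ in the case of triangles. To our knowledge, all the constructions in print are compatible with a {\it quasipolynomial} bound $\delta\ge\exp(-\log^C(1/\epsilon))$.

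Our main result is that no such bound holds, even for one equation and groups of fixed exponent.

\begin{theorem}\label{t.main}
There is an absolute constant $c>0$ such that the following holds for every small enough $\epsilon>0$ and every $r$ large enough in terms of $\epsilon$. Let $G=\z_{30030}^{\,r}$ and $n=|G|$. There are sets $X_1,\ldots,X_4\subset G$ such that the equation
\begin{equation}\label{eq:main}
1001\,x_1+195\,x_2+110\,x_3+42\,x_4=0
\end{equation}
has at most
$$
\exp\left(-\exp\left(c\sqrt{\log(1/\epsilon)}\right)\right)n^3
$$
solutions in $X_1\times\cdots\times X_4$, and some solution survives every deletion of at most $\epsilon n$ elements from each set.
\end{theorem}

The coefficients of \eqref{eq:main} are coprime, so Theorem \ref{t.ksv} applies to it. What matters is that every two of them have a common prime factor which divides neither of the other two. The translation--invariant equation $750x_1+273x_2=308x_3+715x_4$ would do as well. The group $G$ is a product of six vector spaces, and in each of them separately the bound is polynomial.

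The construction covers all but one of the nontrivial dimensions.

\begin{theorem}\label{t.all}
Let $m\ge k+2$ and $(k,m)\ne(1,3)$. If $\epsilon$ is small enough in terms of $m$, then
$$
\delta_{k,m}(\epsilon)\le\exp\left(-\exp\left(c\sqrt{\log(1/\epsilon)}\right)\right),
$$
where $c>0$ is absolute. This remains true if only cyclic groups are allowed in Theorem \ref{t.ksv}.
\end{theorem}

We do not improve on Behrend's bound in the remaining case, nor for equation \eqref{eq:green}. We show instead that the remaining case is the problem of Ruzsa and Szemer\'edi in disguise. Let $\delta_\triangle(\epsilon)$ be the supremum of those $\delta$ for which every tripartite graph with parts $V_1,V_2,V_3$ and at most $\delta|V_1||V_2||V_3|$ triangles can be made triangle--free by deleting at most $\epsilon|V_i||V_j|$ edges between each two parts $V_i,V_j$.

\begin{theorem}\label{t.three}
For $0<\epsilon<1/12$ we have
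$$
\delta_\triangle(\epsilon/3)\le\delta_{1,3}(\epsilon)\le 8\,\delta_\triangle(12\epsilon).
$$
The second inequality holds even if Theorem \ref{t.ksv} is restricted to the equation $2x_1+3x_2+5x_3=0$ over the groups $\z_{30}^{\,r}$.
\end{theorem}

A solution of \eqref{eq:main} amounts to four players, every two of whom share an independent variable. We use the language of protocols, as is done for Behrend--type constructions in \cite{CFL,LPS,AS}. The players have to check many relations $a+b+c\equiv0\pmod M$. Following Behrend, they add up squares, and the sum splits into terms which single players can compute. The obstacle is the carry: with suitable representatives, $a+b+c$ may be $0$ or $M$, and discarding one of the two values loses a constant factor per relation.

We keep the carries, and record them in a secret--shared form which biases the view of no player. Checking that this has been done correctly takes new relations of the same kind, but only half as many. We can therefore iterate.

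The sharing is an instance of Beaver's multiplication protocol \cite{Beaver}. The idea of certifying a statement through the views of the parties to a private computation is that of Ishai, Kushilevitz, Ostrovsky and Sahai \cite{IKOS}. Hiding a small vector as the difference of two points of a large box goes back at least to Fischer et al.\ \cite{Fischer}. The proofs below rely on none of these papers.

Section \ref{s.cert} introduces {\it certificates}, the objects on which the induction runs. Section \ref{s.halving} contains the inductive step, whose outcome is stated as Proposition \ref{p.sets}. Theorems \ref{t.main} and \ref{t.all} are deduced in Section \ref{s.proof}. The last section deals with three variables and proves Theorem \ref{t.three}.

\section{Boards and certificates}\label{s.cert}

The {\it players} are $1,2,3,4$. By a {\it pair} or a {\it triple} we mean a set of two or three players, and $ij=ji$ stands for the pair $\{i,j\}$.

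\begin{definition}[Board]
A {\rm board} is a product $V=\prod_e V_e$ of nonempty finite sets indexed by the six pairs. The {\rm view} that player $i$ has of a point $v\in V$ is $v^i=(v_e)_{e\ni i}$, and $V^i=\prod_{e\ni i}V_e$ is the set of all such views. A random point $v$ of $V$ is {\rm private} if $v^i$ is uniformly distributed on $V^i$ for each $i$.
\end{definition}

We describe a board by listing variables, each of them written on one pair. Then $V_e$ is the product of the ranges of the variables written on $e$. Products of boards are taken pair by pair.

Fix an integer $M\ge2$. A {\it relation} on a triple $\{i,j,k\}$ consists of three terms in $\z_M$, which are functions of the variables on $ij$, on $ik$ and on $jk$ respectively. It {\it holds} if the three terms add up to zero.

Let $I_h$ be the board which has $h$ relations on each of the four triples, the $12h$ terms being its variables. A point of $I_h$ is {\it valid} if all the $4h$ relations hold. The valid points form a proportion $M^{-4h}$ of $I_h$. A player sees at most two terms of each relation, so a uniformly chosen valid point is private.

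\begin{definition}[Certificate]
A {\rm certificate of rate $\kappa$} for $I_h$ consists of a board $Y$, a random element $\omega$ of a finite set, sets $Z_i(\omega)\subset I_h^i\times Y^i$ for the four players, and a distribution $\pi_x$ on $Y$ for each valid $x$. We say that $(x,y)$ is {\rm accepted} for $\omega$ if $(x^i,y^i)\in Z_i(\omega)$ for all $i$, and we require the following.
\begin{itemize}
\item[{\rm C1:}] For each valid $x$, a point with distribution $\pi_x$ is private.
\item[{\rm C2:}] If $(x,y)$ is accepted for some $y$ and $\omega$, then $x$ is valid.
\item[{\rm C3:}] If $x$ is valid and $y$ is drawn from $\pi_x$ independently of $\omega$, then $(x,y)$ is accepted with probability at least $\kappa$.
\end{itemize}
\end{definition}

The induction starts from the following trivial certificate.

\begin{lemma}\label{l.base}
The board $I_h$ has a certificate of rate $M^{-8h}$.
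\end{lemma}

\begin{proof}
Let $Y$ have one point, let $\omega$ be a uniformly chosen valid point of $I_h$, and let player $i$ accept when $x^i=\omega^i$. All four accept if and only if $x=\omega$, and there are $M^{8h}$ valid points.
\end{proof}

A certificate of large rate provides sets which contain few points, although a private point has a good chance of being among them.

\begin{lemma}\label{l.fix}
If $I_h$ has a certificate of rate $\kappa$, then there are a board $V$, sets $Z_i\subset V^i$ and a private random point $v$ of $V$ such that
\begin{itemize}
\item[{\rm (i)}] at most $M^{-4h}|V|$ points of $V$ have their four views in $Z_1,\ldots,Z_4$;
\item[{\rm (ii)}] with probability at least $\kappa$ we have $v^i\in Z_i$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V=I_h\times Y$ and $v=(x,y)$, where $x$ is a uniformly chosen valid point and $y$ is drawn from $\pi_x$. The view $x^i$ is uniform and, by C1, $y^i$ is uniform conditionally on $x$. Hence $v$ is private. By C3 there is a value of $\omega$ for which $v$ is accepted with probability at least $\kappa$. Put $Z_i=Z_i(\omega)$ for this value. Part (i) follows from C2.
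\end{proof}

\section{A halving lemma}\label{s.halving}

In this section we obtain a certificate for $I_h$ from one for $I_{h/2}$, dividing the rate by a polynomial factor only.

Fix a positive integer $N$, which will be an upper bound for $h$. Let
$$
K=96!\,N,\qquad R_\ell=1+\ell K\quad(1\le \ell\le96),\qquad M=R_1R_2\cdots R_{96}.
$$
The numbers $R_\ell$ are odd and larger than $96N$. They are pairwise coprime: a prime dividing two of them divides $(\ell-\ell')K$ for some $0<\ell-\ell'<96$, hence it divides $K$, which is impossible.

For $s\in\z_M$, let $\langle s\rangle_\ell$ be the integer of least absolute value which is congruent to $s$ modulo $R_\ell$. Let
$$
S=\{s\in\z_M:\ \langle s\rangle_\ell=\pm1\text{ for all }\ell\}.
$$
This is a multiplicative group in which every element has square $1$. By the Chinese remainder theorem, its elements correspond to the sequences of $96$ signs.

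We first explain how a player can be told the sum of three values which the player does not see.

\begin{definition}[Transmission]
Let $i$ be a player. For each of the three pairs $jk$ not containing $i$, let $z_{jk}\in\z_M$ be a function of the variables on $jk$, and let $z$ be the sum of these three values. A {\rm transmission} of $z$ to player $i$ has nine new variables in $\z_M$:
\begin{itemize}
\item a variable $\rho_{jk}$ on each pair $jk$ not containing $i$;
\item a variable $w_{j,k}$ on the pair $ij$, for each ordered pair $(j,k)$ of distinct players other than $i$.
\end{itemize}
It has one relation on each triple. On the triple not containing $i$, the relation says that the three $\rho_{jk}$ add up to zero. On the triple $\{i,j,k\}$ it is
$$
(z_{jk}+\rho_{jk})+w_{j,k}+w_{k,j}=0.
$$
The {\rm message} is $\mu=-\sum w_{j,k}$, where the sum has six terms. It is a function of the view of player $i$.
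\end{definition}

\begin{lemma}\label{l.trans}
If the four relations of a transmission hold, then $\mu=z$. Moreover, fix the values $z_{jk}$ and choose the nine variables uniformly among the solutions of the four relations. Then the six variables seen by player $i$ are uniform subject to $\mu=z$, and the four variables seen by any other player are uniform in $\z_M^4$.
\end{lemma}

\begin{proof}
Adding the three relations which involve $i$ and subtracting the fourth gives $\mu=z$.

A uniform solution is obtained by choosing the $\rho_{jk}$ uniformly with sum zero, and then splitting each value $-(z_{jk}+\rho_{jk})$ as $w_{j,k}+w_{k,j}$, uniformly and independently. The three values to be split are uniform subject to having sum $-z$, which proves the statement about player $i$. A player $j\ne i$ sees two of the $\rho$'s and one part of each of two different splittings. These four values are uniform and independent.
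\end{proof}

We next share an element of $S$ between every two players of a triple, while hiding it from all four.

\begin{lemma}[Sharing]\label{l.share}
Let $T$ be a triple. There are a board $W$ with twelve relations on each of the four triples, a function $E:W\to S$, and functions $s_{i,j}:W^i\to\z_M$ for the six ordered pairs $(i,j)$ of distinct players of $T$, with the following properties.
\begin{itemize}
\item[{\rm (i)}] At every point of $W$ where all the relations hold, $s_{i,j}+s_{j,i}=E$ for each pair $ij\subset T$.
\item[{\rm (ii)}] For each $E_0\in S$ there is a private random point of $W$ at which all the relations hold, $E=E_0$, and each $s_{i,j}$ is uniformly distributed on $\z_M$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $T=\{1,2,3\}$. Start with the following {\it initial variables}:
$$
\begin{array}{ll}
\sigma\in S\text{ and }p\in\z_M\text{ on }14,\qquad&\tau\in S\text{ on }23,\\[2pt]
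\xi_2,\eta_2,\zeta_2\in\z_M\text{ on }34,&\xi_3,\eta_3,\zeta_3\in\z_M\text{ on }24.
\end{array}
$$
Put $E=\sigma\tau$. Add twelve transmissions, one for each entry in the last column of this table.
$$
\begin{array}{c|l|l}
\text{player}&\text{initial variables seen}&\text{values transmitted to the player}\\ \hline
1&\sigma,\ p&\xi_j,\ \ \tau+\eta_j,\ \ \zeta_j\qquad(j=2,3)\\
2&\tau,\ \xi_3,\ \eta_3,\ \zeta_3&p,\ \ \sigma+\xi_2,\ \ \xi_2\eta_2+\zeta_2\\
3&\tau,\ \xi_2,\ \eta_2,\ \zeta_2&p+\sigma,\ \ \sigma+\xi_3,\ \ \xi_3\eta_3+\zeta_3\\
4&\sigma,\ p,\ \xi_j,\ \eta_j,\ \zeta_j\ \ (j=2,3)&
\end{array}
$$
Each entry is a sum of functions of single pairs not containing its receiver, as the definition requires. This defines $W$ and its relations.

Writing $[z]$ for the message in the transmission of $z$, set
\begin{align*}
s_{2,3}&=-\tau[p],& s_{3,2}&=\tau[p+\sigma],\\
s_{1,j}&=-[\xi_j][\tau+\eta_j]-[\zeta_j],& s_{j,1}&=\tau[\sigma+\xi_j]+[\xi_j\eta_j+\zeta_j]\qquad(j=2,3).
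\end{align*}
Each $s_{i,j}$ is a function of the view of player $i$. If all the relations hold, Lemma \ref{l.trans} allows us to drop the brackets. Then $s_{2,3}+s_{3,2}=\sigma\tau$ and
$$
s_{1,j}+s_{j,1}=-\xi_j\tau-\xi_j\eta_j-\zeta_j+\tau\sigma+\tau\xi_j+\xi_j\eta_j+\zeta_j=\sigma\tau,
$$
which proves (i).

For (ii), choose $\sigma$ uniformly in $S$, put $\tau=\sigma E_0$, and choose the other initial variables uniformly and independently. Then fill in the twelve transmissions independently, as in Lemma \ref{l.trans}. All the relations hold and $E=E_0$. Since $\tau$ is invertible, the presence of $p$ or of $\zeta_j$ makes each $s_{i,j}$ uniform.

It remains to check privacy. Each row of the table lists exactly one of $\sigma,\tau$ in its middle column, and this variable is uniform in $S$. Conditionally on $\sigma$ and $\tau$, the remaining entries of the row are independent and uniform in $\z_M$, as inspection shows. Thus the initial variables seen by a player and the messages to that player are jointly uniform.

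Now condition on all the initial variables. By Lemma \ref{l.trans}, the player's views of the twelve transmissions are independent. Each is uniform if the player is not the receiver, and uniform subject to the value of the message otherwise. The message is a surjective linear function of the receiver's six variables, so all its fibres have the same size. Hence the whole view of the player is uniform.
\end{proof}

The next lemma is the key step. Each use of Lemma \ref{l.share} costs $12$ relations on every triple, and it hides the carries of $96$ relations on one triple.

\begin{lemma}[Halving]\label{l.halve}
Let $h\le N$ be a positive multiple of $96$ and let $L=65hM^2$. If $I_{h/2}$ has a certificate of rate $\kappa$, then $I_h$ has a certificate of rate $\kappa/(2L^3)$.
\end{lemma}

\begin{proof}
Split the $h$ relations on each triple into {\it blocks} of $96$, and number the relations of each block by $\ell=1,\ldots,96$. There are $h/24$ blocks in all. For each block, take a copy of the board of Lemma \ref{l.share} for the triple of that block. Let $Y^\circ$ be the product of these copies.

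The board $Y^\circ$ has $12\cdot h/24=h/2$ relations on each triple. Their terms define a map $f:Y^\circ\to I_{h/2}$ in which $f(y^\circ)_e$ depends only on $y^\circ_e$. Let $Y'$, $\omega'$, $Z_i'(\omega')$ and $\pi'$ be the given certificate for $I_{h/2}$. The board of the new certificate is $Y=Y^\circ\times Y'$.

Consider the $\ell$--th relation of a block on a triple $T=\{i,j,k\}$, where $i<j<k$. Represent its terms on $ij$ and $ik$ by integers $a,b\in[0,M-1]$, and its term on $jk$ by an integer $c\in[-(M-1),0]$. Put
$$
\alpha_{ij}=2a-M,\qquad\alpha_{ik}=2b,\qquad\alpha_{jk}=2c,\qquad D=\alpha_{ij}+\alpha_{ik}+\alpha_{jk}.
$$
Since $-M<a+b+c<2M$, we have $|D|\le3M$, and the relation holds if and only if $D=\pm M$. With the functions $s_{u,v}$ of this block, form the integer
\begin{equation}\label{eq:term}
D^2+M^2-2M\sum_{(u,v)}\alpha_{uv}\langle s_{u,v}\rangle_\ell,
\end{equation}
where $(u,v)$ runs over the six ordered pairs of distinct players of $T$.

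Any two pairs in $T$ have a player in common. Hence, once $D^2$ is expanded, each summand of \eqref{eq:term} is a function of the view of a single player. Assign it to such a player. Let $U_i$ be the sum of everything assigned to player $i$, over all the $4h$ relations.

Let $\omega=(\omega',t_1,\ldots,t_4)$, where $(t_1,\ldots,t_4)$ is uniform among the elements of $\z_L^4$ with sum zero and is independent of $\omega'$. Player $i$ accepts $(x,y^\circ,y')$ when the following three tests, which depend only on the view of that player, are passed.
\begin{itemize}
\item[T1:] $(f(y^\circ)^i,(y')^i)\in Z_i'(\omega')$.
\item[T2:] $|\langle s_{i,j}\rangle_\ell|\le(R_\ell-3)/2$ for every block whose triple contains $i$, every other player $j$ of that triple and every $\ell$.
\item[T3:] $U_i\equiv t_i\pmod L$.
\end{itemize}

\begin{claim}\label{c.squares}
If $f(y^\circ)$ is valid and all the players pass T2, then
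\begin{equation}\label{eq:squares}
U_1+U_2+U_3+U_4=\sum\big(D-M\langle E\rangle_\ell\big)^2,
\end{equation}
where the sum runs over the $4h$ relations of $I_h$, and $E$ is the function of the corresponding block.
\end{claim}

\begin{proof}
By Lemma \ref{l.share}(i), the integer $\langle s_{u,v}\rangle_\ell+\langle s_{v,u}\rangle_\ell-\langle E\rangle_\ell$ is a multiple of $R_\ell$. By T2 its absolute value is at most $R_\ell-2$, so it is zero. Therefore \eqref{eq:term} equals $D^2+M^2-2MD\langle E\rangle_\ell$. This is the required square, because $\langle E\rangle_\ell=\pm1$.
\end{proof}

\begin{claim}
Property C2 holds.
\end{claim}

\begin{proof}
Suppose that all the tests are passed. By T1 and property C2 of the given certificate, $f(y^\circ)$ is valid, so Claim \ref{c.squares} applies. The right--hand side of \eqref{eq:squares} lies between $0$ and $4h(4M)^2<L$. By T3 it is a multiple of $L$, so it vanishes. Hence $D=\pm M$ for every relation, and $x$ is valid.
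\end{proof}

We now define $\pi_x$ for a valid $x$. In each block, let $E_0$ be the element of $S$ with $\langle E_0\rangle_\ell=D/M$ for the $\ell$--th relation of the block, for all $\ell$. Choose the corresponding factor of $y^\circ$ as in Lemma \ref{l.share}(ii), independently for different blocks. Then $f(y^\circ)$ is valid, and we draw $y'$ from $\pi'_{f(y^\circ)}$.

\begin{claim}
Property C1 holds, and C3 holds with rate $\kappa/(2L^3)$.
\end{claim}

\begin{proof}
The point $y^\circ$ is private, and $y'$ is private conditionally on $y^\circ$. This gives C1.

Each $s_{i,j}$ is uniform, so each inequality in T2 fails with probability $2/R_\ell<1/(48N)$. There are $(h/24)\cdot6\cdot96=24h$ such inequalities. Hence all the players pass T2 with probability at least $1/2$.

Fix a value of $y^\circ$ for which this happens. By Claim \ref{c.squares} and the choice of $E_0$ we have $U_1+\cdots+U_4=0$. So all the players pass T3 with probability $L^{-3}$, an event determined by $(t_1,\ldots,t_4)$. Independently, they all pass T1 with probability at least $\kappa$.
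\end{proof}

This completes the proof of Lemma \ref{l.halve}.
\end{proof}

Iterating the last lemma gives the result which will be used in the next section.

\begin{proposition}\label{p.sets}
There is an absolute constant $C$ such that, for every integer $t\ge1$, there are a board $V$, sets $Z_i\subset V^i$ and a private random point $v$ of $V$ with the following properties.
\begin{itemize}
\item[{\rm (i)}] At most $\frac1{64}\exp(-2^t)|V|$ points of $V$ have their four views in $Z_1,\ldots,Z_4$.
\item[{\rm (ii)}] With probability at least $\exp(-Ct^2)$ we have $v^i\in Z_i$ for all $i$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $N=48\cdot2^t$. Then $M\le(97K)^{96}$, so $\log M=O(t)$. By Lemma \ref{l.base}, $I_{48}$ has a certificate of rate $M^{-384}$. Applying Lemma \ref{l.halve} with $h=96,192,\ldots,N$, we obtain a certificate for $I_N$ of rate at least
$$
M^{-384}\big(2(65NM^2)^3\big)^{-t}\ge\exp(-Ct^2).
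$$
Since $M^{-4N}\le2^{-N}\le\frac1{64}\exp(-2^t)$, Lemma \ref{l.fix} concludes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t.main} and \ref{t.all}}\label{s.proof}

It remains to realize a board inside the solution set of a linear system. This reverses the passage from systems to hypergraphs made in \cite{KSV13,Vena}.

\begin{definition}[Split matrix]
A $k\times4$ integer matrix $A$ {\rm splits} over a set $Q$ of primes if the six pairs can be partitioned into sets $\E_q$, $q\in Q$, each made of $k$ disjoint pairs, so that the following holds. For each $q\in Q$, the system $Ax=0$ is row--equivalent over $\F_q$ to a system
$$
\lambda_{i,j}x_i=\lambda_{j,i}x_j\qquad(ij\in\E_q)
$$
whose coefficients are all nonzero.
\end{definition}

Such a matrix has rank $k$ modulo each $q\in Q$. Hence $d_k(A)$ is coprime with the primes of $Q$.

\begin{lemma}\label{l.encode}
Let $t$ and $V$ be as in Proposition \ref{p.sets}, and let $A$ split over $Q$. Let $G=\bigoplus_{q\in Q}G_q$, where $G_q$ is a finite vector space over $\F_q$ with $|G_q|\ge\max_e|V_e|$, and let $n=|G|$. There are sets $X_1,\ldots,X_4\subset G$ and a random solution $x$ of $Ax=0$ such that
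\begin{itemize}
\item[{\rm (i)}] at most $\exp(-2^t)\,n^{4-k}$ solutions lie in $X_1\times\cdots\times X_4$;
\item[{\rm (ii)}] $x\in X_1\times\cdots\times X_4$ with probability at least $\exp(-Ct^2)$;
\item[{\rm (iii)}] each $x_i$ takes any given value with probability at most $8/n$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x_{i,q}$ for the component of $x_i$ in $G_q$, and call it {\it free} if $i$ lies in no pair of $\E_q$. For a solution $x$ and a pair $e=ij\in\E_q$, put
$$
g_e=\lambda_{i,j}x_{i,q}=\lambda_{j,i}x_{j,q}\in G_q.
$$
The $n^{4-k}$ solutions correspond bijectively to the choices of the six $g_e$ and of the free components. The element $x_i$ determines, and is determined by, its own free components and the three $g_e$ with $e\ni i$.

For $e\in\E_q$, choose a map $\varphi_e:G_q\to V_e$ whose fibres differ in size by at most one. All its fibres have size between $|G_q|/(2|V_e|)$ and $2|G_q|/|V_e|$. Let $X_i$ be the set of those $x_i\in G$ for which $(\varphi_e(g_e))_{e\ni i}\in Z_i$.

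For a uniformly chosen solution, the $g_e$ are independent and uniform. So $(\varphi_e(g_e))_e$ takes each value with probability at most $2^6/|V|$, and (i) follows from Proposition \ref{p.sets}(i).

To define $x$, draw the private point $v$. Then choose each $g_e$ uniformly in $\varphi_e^{-1}(v_e)$ and each free component uniformly, all independently. Part (ii) is Proposition \ref{p.sets}(ii). A given value of $x_i$ prescribes $v^i$, which is uniform on $V^i$. It also prescribes one element in each of three fibres, and the free components of $x_i$. By the lower bound on the size of the fibres, its probability is at most $2^3/n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.all}]
Given $m\ge4$ and a small $\epsilon>0$, let $t$ be the largest integer such that
\begin{equation}\label{eq:t}
8m\epsilon<\exp(-Ct^2).
\end{equation}
If $\epsilon$ is small enough in terms of $m$, then $t\ge1$ and $2^t\ge\exp(c\sqrt{\log(1/\epsilon)})$ for an absolute constant $c>0$.

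Suppose that we have sets $X_1,\ldots,X_m$ and a random solution which satisfy (ii) and (iii) of Lemma \ref{l.encode}, with $m$ in place of $4$. Delete at most $\epsilon n$ elements from each set. By (iii), the random solution uses a deleted element with probability at most $8m\epsilon$. By (ii) and \eqref{eq:t}, some solution survives. It is therefore enough to construct systems and sets with properties (i)--(iii).

We have
$$
1001=7\cdot11\cdot13,\qquad195=3\cdot5\cdot13,\qquad110=2\cdot5\cdot11,\qquad42=2\cdot3\cdot7.
$$
So, modulo $2,3,5,7,11,13$, equation \eqref{eq:main} involves exactly the variables of the pairs $12,13,14,23,24,34$ respectively. It splits over these six primes, whose product is $30030$. Lemma \ref{l.encode} with $G_q=\F_q^{\,r}$ proves Theorem \ref{t.main}.

For Theorem \ref{t.all}, let first $m=4$ and $k\in\{1,2\}$. Take a set $Q$ of $6/k$ primes larger than every $|V_e|$. Let the sets $\E_q$ be the six single pairs if $k=1$, and the three perfect matchings if $k=2$. By the Chinese remainder theorem there is a $k\times4$ integer matrix which, modulo each $q\in Q$, is the matrix of the system $x_i-x_j=0$, $ij\in\E_q$. Lemma \ref{l.encode} applies to it with $G_q=\z_q$, and then $G$ is cyclic.

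We may enlarge a system by a new variable whose set is the whole of $G$, in two ways. The variable may appear in no equation, in which case we choose it uniformly and independently in the random solution. Or it may come with a new equation which makes it equal to $x_1$. Both operations preserve (ii), (iii), the proportion of the solutions which lie in the sets, and the fact that the matrix has full row rank modulo each $q\in Q$. Starting from $(1,4)$ they reach every $(k,m)$ with $m\ge k+3$. Starting from $(2,4)$ they reach every $(k,k+2)$ with $k\ge2$. This completes the proof.
\end{proof}

\section{On equations in three variables}\label{s.three}

The fourth player is needed throughout the proof of Lemma \ref{l.share}. Every transmission uses all four triples, and the factors of the secret $\sigma\tau$ are written on disjoint pairs. We have no substitute with three players. By Theorem \ref{t.three}, a substitute would give a new lower bound for the triangle removal lemma.

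The first inequality of that theorem is a variant of the argument in \cite{KSV09}, adapted to coefficients which need not be invertible.

\begin{proof}[Proof of Theorem \ref{t.three}]
Throughout, $\{i,j,l\}=\{1,2,3\}$. Consider an equation $a_1x_1+a_2x_2+a_3x_3=b$ over a group $G$ of order $n$, with $\gcd(a_1,a_2,a_3,n)=1$. It has a solution, so after translating the sets we may assume that $b=0$. Let $H$ be the group of its $n^2$ solutions and let $H_i=\{x\in H:x_i=0\}$. For $x\in H$ we have
$$
a_1x=(-a_2x_2,\,a_1x_2,\,0)+(-a_3x_3,\,0,\,a_1x_3)\in H_3+H_2,
$$
and similarly for $a_2x$ and $a_3x$. Some integer combination of the $a_i$ is $1$ modulo $n$, so $H=H_1+H_2+H_3$.

Form a tripartite graph with parts $H_1,H_2,H_3$. Give the pair $(y_j,y_l)\in H_j\times H_l$ the label $(y_j+y_l)_i$, and make it an edge if its label is in $X_i$. Then $(y_1,y_2,y_3)$ is a triangle if and only if $y_1+y_2+y_3\in X_1\times X_2\times X_3$. So the density of triangles equals the proportion of the solutions which lie in the sets. If this is less than $\delta_\triangle(\epsilon/3)$, we can destroy all the triangles by deleting a proportion at most $\epsilon/3$ of each $H_j\times H_l$.

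The labelling is a homomorphism, so all the labels which occur do so equally often. Delete such a label from $X_i$ when at least a third of the pairs carrying it have been deleted. At most $\epsilon n$ elements of $X_i$ are lost. Suppose that a solution $x$ survives, and choose $(y_1,y_2,y_3)$ uniformly with sum $x$. Then $(y_j,y_l)$ is uniform among the pairs with label $x_i$, because $x-y_j-y_l\in H_i$ for each such pair. Each of the three edges has been deleted with probability less than $1/3$. So a triangle survives, a contradiction. This proves the first inequality.

For the second, let $\delta$ be admissible for $\epsilon$ and the equation $2x_1+3x_2+5x_3=0$ over all the groups $G=\z_{30}^{\,r}$. Let $\Gamma$ be a tripartite graph with parts $V_1,V_2,V_3$ and density of triangles at most $\delta/8$. Let $(q_1,q_2,q_3)=(2,3,5)$, and take $r$ with $2^r\ge\max_i|V_i|$.

Modulo $q_i$ the equation ties $x_j$ to $x_l$ and leaves $x_i$ free. As in Lemma \ref{l.encode}, a solution is given by three elements $g_i\in\F_{q_i}^{\,r}$ and three free components, and $x_i$ is given by $g_j$, $g_l$ and its own free component. Choose maps $\varphi_i:\F_{q_i}^{\,r}\to V_i$ whose fibres differ in size by at most one. Say that $x_i$ {\it lies over} the pair $(\varphi_j(g_j),\varphi_l(g_l))$, and let $X_i$ consist of the elements which lie over an edge of $\Gamma$.

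At most $\delta n^2$ solutions are in $X_1\times X_2\times X_3$, so they can be destroyed by deleting at most $\epsilon n$ elements from each set. Delete an edge between $V_j$ and $V_l$ when at least a third of the elements over it have been deleted. At least $n/(4|V_j||V_l|)$ elements lie over each edge, so at most $12\epsilon|V_j||V_l|$ edges are lost. If a triangle survived, a uniformly chosen solution over it would have each $x_i$ uniform over the corresponding edge. It would avoid the deleted elements with positive probability, a contradiction. Hence $\delta_\triangle(12\epsilon)\ge\delta/8$.
\end{proof}

Thus, in the range $m\ge k+2$, Theorem \ref{t.ksv} has a quasipolynomial bound if and only if $(k,m)=(1,3)$ and the triangle removal lemma has one. We do not know whether the bound of Theorem \ref{t.main} is close to the truth for a single equation. The square root in it arises because each of the $t$ halvings costs a factor $\exp(O(t))$ in the rate.

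\end{document}
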